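\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\vk}{\varkappa}

\begin{document}

\title[Hierarchical Quantum Oscillators: Universality]
{A Hierarchical Model of Quantum Anharmonic Oscillators: Universality at the Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{82B27; 82B28; 82B10}
\keywords{Euclidean Gibbs states; Dyson's model; non-Gaussian fixed point; GHS inequality}

\begin{abstract}
We study the hierarchical model of quantum quartic oscillators with interaction decaying as $(\text{distance})^{-1-\delta}$. For every $\delta\in(0,1)$, every mass and every strength of the anharmonicity, we prove that the Matsubara functions of the fluctuation operator converge at each critical point of positive temperature. The limits are given by the moments of one probability measure, which depends only on $\delta$ and on the branching number. This measure is Gaussian if and only if $\delta\le 1/2$. For $\delta>1/2$ it is the unique non-Gaussian fixed point of Dyson's renormalization map with concave magnetization. The same limit is obtained for the classical hierarchical Ising and $\phi^4$ models. The proof uses no small parameter and no computer.
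\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Consider quantum particles labelled by $l\in\mathbb{N}_0$, with momenta $\mathfrak p_l$, displacements $\mathfrak q_l$ and formal Hamiltonian
\begin{equation}\label{H}
H=-\frac12\sum_{l,l'}J_{ll'}\mathfrak q_l\mathfrak q_{l'}
+\sum_l\Big[\frac{1}{2\mathfrak m}\mathfrak p_l^2+\frac a2\mathfrak q_l^2+b\mathfrak q_l^4\Big].
\end{equation}
Here $\mathfrak m,b>0$, $a\in\R$, and $J_{ll'}=J[d(l,l')+1]^{-1-\delta}$ for $l\ne l'$, where $J>0$ and $d$ is the hierarchical distance with branching number $\vk\ge2$. Let $H_n$ and $\varrho_{\beta,n}$ be the Hamiltonian and the Gibbs state of a block $\Lambda_n$ of $\vk^n$ particles. The fluctuations in this block are described by the operators $Q_n^{(\alpha)}=\vk^{-n(1+\alpha)/2}\sum_{l\in\Lambda_n}\mathfrak q_l$ and by their Matsubara functions
\begin{equation}\label{Gam}
\Gamma^{\alpha,n}_{2k}(\tau_1,\dots,\tau_{2k})
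=\varrho_{\beta,n}\Big(\prod_{j=1}^{2k}e^{-\tau_jH_n}Q_n^{(\alpha)}e^{\tau_jH_n}\Big),
\quad 0\le\tau_1\le\dots\le\tau_{2k}\le\beta,
\end{equation}
which we extend symmetrically to $[0,\beta]^{2k}$.

Albeverio, Kondratiev, Kozak and Kozitsky \cite[Theorem 2.2]{AKKK} proved that, for $\delta<1/2$, one can choose $a,b,\mathfrak m$ so that the following holds for some $\beta_*$. At $\beta=\beta_*$ the functions $\Gamma^{\delta,n}_{2k}$ converge to Gaussian moments, and for $\beta<\beta_*$ the functions $\Gamma^{\alpha,n}_{2k}$ with $\alpha>0$ tend to zero. Their choice makes $b$ small.

We remove the restrictions on the parameters and treat all $\delta\in(0,1)$, the whole range in which Dyson's ferromagnet has a phase transition \cite{Dy}. Theorem \ref{main} gives, for each $\beta>0$, a critical coupling $J_c(\beta)$ such that:
\begin{itemize}
\item[(a)] at $J=J_c(\beta)$ all $\Gamma^{\delta,n}_{2k}$ converge uniformly, and up to an explicit scale factor the limits are the moments of a measure $\lambda_*$ independent of $\mathfrak m,a,b,\beta$;
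\item[(b)] for $J<J_c(\beta)$ the functions $\Gamma^{0,n}_{2k}$ stay bounded;
\item[(c)] for $J>J_c(\beta)$ there is long-range order.
\end{itemize}
The measure $\lambda_*$ is Gaussian for $\delta\le1/2$ and non-Gaussian for $\delta>1/2$. Corollary \ref{temp} restates this with the temperature as the variable, as in \cite{AKKK}.

The closest other results concern classical spins, where $\delta=2/d$ imitates dimension $d$; see the survey \cite{Bl}. Bleher and Sinai proved convergence near the Gaussian fixed point for $\delta<1/2$ \cite{BS1}. For $\delta$ slightly above $1/2$ they constructed a non-Gaussian fixed point and proved convergence near it \cite{BS2}; see also \cite{CE}. Koch and Wittwer constructed such a fixed point for $d=3$ \cite{KW1,KW2}. For $d\ge4$ the weakly coupled $\phi^4$ model is understood in detail, see \cite{MPS}, and Hara, Hattori and Watanabe treated the Ising model with $d=4$ by a computer-assisted proof \cite{HHW}. In the local potential approximation, where the fixed point equation is an ordinary differential equation, existence and uniqueness results are due to Felder \cite{Fe} and Lima \cite{Li}. Results without a small parameter are known for translation invariant ferromagnets in effective dimension at least four \cite{ADC,Pa}, and for hierarchical percolation \cite{Hu1,Hu2}. We know of no earlier proof of existence of the non-Gaussian fixed point for all $\delta\in(1/2,1)$, or of its uniqueness and global attraction, even for classical spins. We therefore record the classical case as Theorem \ref{classical}.

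The proof runs as follows. From \cite{AKKK} we take the Euclidean representation, the bound on the nonzero Matsubara modes, and the criterion that the model is subcritical once the variance $u_n$ of the zero mode falls below $1$. Lemma \ref{dyson}, a variant of Dyson's argument \cite{Dy}, shows that there is long-range order once $u_n$ exceeds a constant $\bar u$. So $1\le u_n\le\bar u$ at a critical point; a similar step appears in \cite{Hu1}. The law of the zero mode then asymptotically follows the classical renormalization map $R$ on a compact set $\CC$ of measures with concave magnetization. The central statement, Lemma \ref{key}, says that $R$ has a strict Lyapunov function on $\CC$ and lists its fixed points. Lemma \ref{notgauss} excludes the Gaussian limit for $\delta>1/2$. It uses the Lee--Yang theorem to show that the fourth cumulant is at least of order $\vk^{-n(1-\delta)}$, which is larger than the quantum corrections.

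The Lyapunov function (Lemma \ref{compact}) is that of the nonlinear power method \cite{Bo}. For $\delta\le1/2$, non-Gaussian fixed points are excluded in Lemma \ref{trivial} by a maximum principle for a quantity suggested by the inequality of Aizenman, Barsky and Fern\'andez \cite{ABF}. The main new step is Lemma \ref{spectrum}: \emph{every} non-Gaussian fixed point in $\CC$ is hyperbolic, with exactly one unstable even direction. Its proof combines three exact identities, the oscillation theory of totally positive kernels \cite{Ka}, and a two-variable maximum principle (Lemma \ref{ratio}). Each such fixed point therefore has an open basin in $\CC$ (Lemma \ref{basin}), and connectedness leaves room for only one. The general plan of deriving nondegeneracy from oscillation properties and explicit identities, and uniqueness from nondegeneracy, is borrowed from the theory of ground states of nonlinear equations, see \cite{FL}.

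\section{Setup and the Theorem}

Fix an integer $\vk\ge2$ and $\delta\in(0,1)$, and put
\begin{gather*}
K=\vk^\delta,\qquad \theta=K-1,\qquad \ell=\vk^{-(1+\delta)/2},\qquad \rho=\vk^{-(1-\delta)/2},\\
J_*=\frac{\theta}{1-\vk^{-1-\delta}},\qquad \zeta=\frac{J}{J_*},\qquad
\bar u=\frac{\vk-1}{\theta(\vk^{1-\delta}-1)}>1 .
\end{gather*}
The blocks are $\Lambda_{n,j}=\{l\in\mathbb{N}_0:\vk^nj\le l<\vk^n(j+1)\}$, and $d(l,l')+1$ is the size of the smallest block containing $l$ and $l'$. As in \cite{AKKK}, the precise meaning of (\ref{H}) is the recursion
\begin{gather*}
H_{0,l}=\frac{1}{2\mathfrak m}\mathfrak p_l^2+\frac a2\mathfrak q_l^2+b\mathfrak q_l^4,\\
H_{n,j}=-\frac{\zeta\theta}{2}\ell^{2n}\Big(\sum_{l\in\Lambda_{n,j}}\mathfrak q_l\Big)^2+\sum_{i\in\Lambda_{1,j}}H_{n-1,i}.
\end{gather*}
In (\ref{Gam}), $\Lambda_n=\Lambda_{n,0}$, $H_n=H_{n,0}$ and
$\varrho_{\beta,n}(A)=\operatorname{trace}(Ae^{-\beta H_n})/\operatorname{trace}e^{-\beta H_n}$.

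To describe the limit we need the classical renormalization map. For a symmetric probability measure $\lambda$ on $\R$, set
\begin{equation}\label{R}
(R\lambda)(ds)=\mathrm{const}\cdot e^{\theta s^2/2}\,\mathrm{Law}\big(\ell(s_1+\dots+s_\vk)\big)(ds),
\end{equation}
where the $s_i$ are independent with law $\lambda$. We say that $R\lambda$ is defined if the right side can be normalized. Write $u(\lambda)$ for the variance, $\lambda^{(r)}$ for the image of $\lambda$ under $s\mapsto rs$, and
\[
f_\lambda(h)=\int e^{hs}\lambda(ds),\qquad m_\lambda=f_\lambda'/f_\lambda .
\]
Let $\G$ be the set of symmetric $\lambda$ such that $u(\lambda)>0$, $f_\lambda$ is finite, and the magnetization $m_\lambda$ is concave on $[0,\infty)$. The last condition is the GHS property. Let $\G_0$ consist of those $\lambda\in\G$ with $\int e^{cs^2}\lambda(ds)<\infty$ for all $c$. It contains the Ising and $\phi^4$ single-spin measures \cite{EMN}. The centered Gaussian measure of variance $u$ is denoted by $\gamma_u$. One has
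\begin{equation}\label{gauss}
R\gamma_u=\gamma_{u'},\qquad 1/u'-1=K(1/u-1),
\end{equation}
and $R\gamma_u$ is defined exactly when this formula gives $1/u'>0$.

\begin{theorem}\label{main}
There is a measure $\lambda_*$, depending only on $\vk$ and $\delta$, whose moments $M_{2k}$ have the following property. For all $\mathfrak m>0$, $b>0$ and $a\in\R$ there is a continuous function $J_c:(0,\infty)\to(0,\infty)$ such that, for every $\beta>0$ and $k\in\mathbb{N}$:
\begin{itemize}
\item[(a)] if $J=J_c(\beta)$, then, uniformly on $[0,\beta]^{2k}$,
\[
\Gamma^{\delta,n}_{2k}(\tau_1,\dots,\tau_{2k})\longrightarrow M_{2k}\Big(\frac{J_*}{\beta J}\Big)^k,\qquad n\to\infty;
\]
\item[(b)] if $J<J_c(\beta)$, then $\Gamma^{\alpha,n}_{2k}=O(\vk^{-nk\alpha})$ uniformly, for every $\alpha\ge0$;
\item[(c)] if $J>J_c(\beta)$, then $\liminf_n\min_{\tau,\tau'}\Gamma^{1,n}_2(\tau,\tau')>0$.
\end{itemize}
For $\delta\le1/2$, $\lambda_*=\gamma_1$. For $\delta>1/2$, $\lambda_*$ is the only fixed point of $R$ in $\G$ other than $\gamma_1$. In that case $\lambda_*\in\G_0$, $M_2>1$ and $M_4<3M_2^2$.
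\end{theorem}

\begin{corollary}\label{temp}
Fix $\mathfrak m,a,b,J$. Unless conclusion {\rm(b)} holds for all $\beta$, there is $\beta_*>0$ such that conclusion {\rm(a)} holds at $\beta=\beta_*$ and conclusion {\rm(b)} holds for all $\beta<\beta_*$. Such a $\beta_*$ exists, in particular, if $a<0$ and $\zeta\mathfrak m(a/b)^2>36\bar u$.
\end{corollary}

The exception cannot be removed, since a small mass suppresses the transition \cite{AKK}. We do not claim that $J_c$ is monotone.

For $\lambda\in\G_0$, the measure $R^n\lambda^{(r)}$ is the law of $r\ell^n\sum_{l\in\Lambda_n}s_l$ in Dyson's classical model with single-spin measure $\lambda$ and $\beta\zeta=r^2$.

\begin{theorem}\label{classical}
For every $\lambda\in\G_0$ there is $r_c>0$ such that $R^n\lambda^{(r_c)}\to\lambda_*$, weakly and with all moments. The variance of $R^n\lambda^{(r)}$ tends to $0$ for $r<r_c$ and to $\infty$ for $r>r_c$.
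\end{theorem}

\section{Euclidean Representation}

The functions (\ref{Gam}) are moments of a probability measure on continuous $\beta$-periodic paths $(\omega_l)_{l\in\Lambda_n}$, see \cite[Section 3]{AKKK} and \cite{AKKR}. Let $\mu_n$ be the law of $\sqrt\zeta\,\ell^n\sum_l\omega_l$. It is invariant under time shifts, and
\[
\zeta^k\,\Gamma^{\delta,n}_{2k}(\tau_1,\dots,\tau_{2k})=\int\omega(\tau_1)\cdots\omega(\tau_{2k})\,\mu_n(d\omega).
\]
Let $\|\cdot\|$ be the norm of $L^2[0,\beta]$, and let $\omega^1,\dots,\omega^\vk$ be independent with law $\mu_n$. The probability measures
\begin{equation}\label{mut}
\mu_{n,t}(d\omega)=\mathrm{const}\cdot e^{t\|\omega\|^2/2}\,\mathrm{Law}\big(\ell(\omega^1+\dots+\omega^\vk)\big)(d\omega),\qquad 0\le t\le\theta,
\end{equation}
switch on the top-level interaction in $\Lambda_{n+1}$, so that $\mu_{n,\theta}=\mu_{n+1}$.

Let $e_q$, $q\in(2\pi/\beta)\mathbb{Z}$, be the real orthonormal trigonometric basis, with $e_0=\beta^{-1/2}$. Write $\omega=se_0+\omega^\perp$, where $s=(\omega,e_0)$. Denote the laws of $s$ under $\mu_n$ and $\mu_{n,t}$ by $\lambda_n$ and $\lambda_{n,t}$, and put $u_n=u(\lambda_n)$. Constants $c,C$ do not depend on $n$ or $t$.

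\begin{proposition}\label{known}
For all values of the parameters the following hold.
\begin{itemize}
\item[(i)] The moments of the paths $\omega_l$ are nondecreasing in each ferromagnetic coupling and nonincreasing in $a$.
\item[(ii)] $\int\omega(\tau)^{2k}d\mu_n\le(2k-1)!!\,\big(\int\omega(0)^2d\mu_n\big)^k$.
\item[(iii)] $\int(\omega,e_q)^2d\mu_n\le\zeta K^{-n}/(\mathfrak mq^2)$ for $q\ne0$.
\item[(iv)] $u_n$ is continuous in $\beta$ and in $J$. If $u_n<1$, then
\begin{equation}\label{down}
1/u_{n+1}-1\ge K(1/u_n-1).
\end{equation}
\item[(v)] The Laplace transforms of $\lambda_n$ and $\lambda_{n,t}$ have the form $\prod_j(1+c_jh^2)$, with $c_j>0$ and $\sum_jc_j<\infty$.
\item[(vi)] $\lambda_n\in\G$.
\end{itemize}
\end{proposition}

These facts are known. The substitution $\mathfrak q\mapsto\sqrt\zeta\,\mathfrak q$ turns the parameters $(J,\mathfrak m,a,b)$ into $(J_*,\mathfrak m/\zeta,a/\zeta,b/\zeta^2)$, which is the normalization of \cite{AKKK}. Claims (ii)--(iv) are then contained in Propositions 3.1, 3.2 and Lemmas 3.5, 5.1 of that paper, none of which restricts $\delta$ or $b$. The other claims come from the approximation of the path measure by finite $\phi^4$ ferromagnets \cite[Section 5]{AKKR}. Claim (i) is the Griffiths inequality. Claim (v) is the Lee--Yang property \cite[Lemma 3.4]{AKKK}, whose proof applies to any nonnegative couplings. For (vi), the approximating magnetizations are concave on $[0,\infty)$ by the GHS inequality \cite{EMN}, and they converge pointwise because the convex functions $\log f$ do.

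\begin{lemma}\label{zero}
One has
\begin{equation}\label{perp}
\int\|\omega^\perp\|^2d\mu_n\le CK^{-n},\qquad
|\zeta\Gamma_2^{\delta,n}(\tau,\tau')-u_n/\beta|\le CK^{-n}.
\end{equation}
If $u_n$ is bounded, then every moment of $\|\omega\|$ under $\mu_n$ is bounded in $n$, and
$\zeta^k\Gamma^{\delta,n}_{2k}-\beta^{-k}\int s^{2k}d\lambda_n\to0$ uniformly.
\end{lemma}

\begin{proof}
The covariance of $\mu_n$ is diagonal in the basis $e_q$, so (\ref{perp}) follows by summing (iii). If $u_n$ is bounded, (ii) bounds all moments of $\omega(\tau)$, hence those of $\|\omega\|$ and $s$. By shift invariance, $\int\omega^\perp(\tau)^2d\mu_n\le CK^{-n}$. Now replace the factors $\omega(\tau_j)$ by $s/\sqrt\beta$ one at a time and apply H\"older's inequality.
\end{proof}

\begin{lemma}\label{dyson}
For all $n$,
\begin{equation}\label{up}
u_{n+1}-\bar u\ge\vk^{1-\delta}(u_n-\bar u).
\end{equation}
The same inequality holds for the variances of $R^n\lambda$, $\lambda\in\G_0$.
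\end{lemma}

\begin{proof}
Put $\eta=\theta\ell^2$ and $s_i=(\omega^i,e_0)$. Let $\langle\cdot\rangle$ be the expectation for the probability measure proportional to $\exp(\frac\eta2\|\sum_i\omega^i\|^2)\prod_i\mu_n(d\omega^i)$. We claim that
\begin{equation}\label{dom}
\langle e^{x(s_1-s_2)}\rangle\le e^{x^2/(\vk\eta)},\qquad x\in\R .
\end{equation}
By monotone convergence we may keep only finitely many modes, including $e_0$, in the norm. Linearize the square by a Gaussian field $ye_0+y^\perp$, and let $\varphi$ be the Laplace transform of $\mu_n$. With $(x_1,\dots,x_\vk)=(x,-x,0,\dots,0)$, the unnormalized expectation is a Gaussian average over $y^\perp$ of
\[
\int e^{-y^2/2\eta}\prod_i\varphi\big((y+x_i)e_0+y^\perp\big)\,dy
=e^{x^2/(\vk\eta)}\int\prod_iG(y+x_i)\,dy,
\]
where $G(y)=\varphi(ye_0+y^\perp)e^{-y^2/(2\vk\eta)}$. By H\"older's inequality the last integral is largest at $x=0$. This proves (\ref{dom}), and hence $\langle(s_1-s_2)^2\rangle\le2/(\vk\eta)$.

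The Griffiths inequality gives $\langle s_i^2\rangle\ge u_n$. Taking expectations in the identity $\vk\sum_is_i^2=(\sum_is_i)^2+\sum_{i<j}(s_i-s_j)^2$, we obtain
\[
\vk^2u_n\le\vk^{1+\delta}\big(u_{n+1}+(\vk-1)/\theta\big),
\]
which is (\ref{up}). In the classical case, omit $y^\perp$.
\end{proof}

We call the parameters \emph{critical} if $1\le u_n\le\bar u$ for all $n$. Otherwise, by (\ref{down}) and (\ref{up}), either $u_n=O(K^{-n})$, or $u_n\ge c\vk^{n(1-\delta)}$ with $c>0$.

\begin{lemma}\label{notgauss}
If $\delta>1/2$ and the parameters are critical, then $\lambda_n$ does not converge weakly to $\gamma_1$.
\end{lemma}

\begin{proof}
For a measure as in Proposition \ref{known}(v), let $u$, $-g$ and $U_6$ be the cumulants of orders $2$, $4$ and $6$. Then $u=2\sum c_j$, $g=12\sum c_j^2$, and
\begin{equation}\label{LY}
U_6=240\sum c_j^3\le6g^{3/2},\qquad \log f(h)\ge \frac{uh^2}{2}-\frac{gh^4}{24}.
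\end{equation}
Let $g_n$ correspond to $\lambda_n$. We first bound it from below.

The joint law of the rescaled paths $\tilde\omega_l=\sqrt\zeta\,\omega_l$ has a density $e^{V}/Z$ with respect to the product of copies of $\mu_0$. By the Schwarz inequality,
\[
0\le V\le\frac\theta2\sum_{j\ge1}K^{-j}\sum_l\|\tilde\omega_l\|^2=\frac12\sum_l\|\tilde\omega_l\|^2 .
\]
Hence $f_{\lambda_n}(\ell^{-n})\le(\int e^{s+\|\omega\|^2/2}d\mu_0)^{\vk^n}=e^{C_0\vk^n}$, with $C_0<\infty$ because $b>0$. By convexity, $\log f_{\lambda_n}(h)\le C_0\rho^{-n}h$ for $0\le h\le\ell^{-n}$. For large $n$ we may take $h=4C_0\rho^{-n}$. Then (\ref{LY}) and $u_n\ge1$ give $g_n\ge6/h^2$, that is,
\begin{equation}\label{glow}
g_n\ge c\,\vk^{-n(1-\delta)} .
\end{equation}

Suppose that $\lambda_n\to\gamma_1$. The density of $\mu_{n,t}$ with respect to $\mu_{n+1}$ is proportional to $e^{-(\theta-t)\|\omega\|^2/2}$, and it is uniformly bounded by Jensen's inequality. So Lemma \ref{zero} shows that the cumulants of $\lambda_{n,t}$ satisfy $u(t)\to1/(K-t)$ and $g(t)\to0$, uniformly in $t$.

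Let $W$ be the logarithm of the Laplace transform of $\lambda_{n,t}$. By (\ref{mut}), up to a term independent of $h$,
\[
\partial_tW=\frac12\big(W''+W'^2\big)+\frac12\,\frac{\int\|\omega^\perp\|^2e^{hs}d\mu_{n,t}}{\int e^{hs}d\mu_{n,t}} .
\]
Differentiate four times at $h=0$. The last term contributes a linear combination, with bounded coefficients, of $\int s^j\|\omega^\perp\|^2d\mu_{n,t}$, $j\le4$. By H\"older's inequality and Lemma \ref{zero}, these integrals are $O(K^{-n(1-\epsilon)})$ for every $\epsilon>0$, hence $O(\vk^{-n/2})$. Therefore
\[
\dot g=4ug-\tfrac12U_6+O(\vk^{-n/2})\ge(4u-3\sqrt g)\,g-C\vk^{-n/2}.
\]
Since $g(0)=\vk^{-1-2\delta}g_n$ and $\exp\int_0^\theta4(K-t)^{-1}dt=\vk^{4\delta}$, integration gives
\[
g_{n+1}\ge(\vk^{2\delta-1}-o(1))\,g_n-C\vk^{-n/2}.
\]
The last term is $o(g_n)$ by (\ref{glow}), because $1-\delta<1/2$. Thus $g_n\to\infty$, which contradicts $g_n\to0$.
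\end{proof}

\section{Proof of the Theorem}

Let $\mathcal B=\{\lambda\in\G:1\le u(\lambda)\le\bar u\}$, with the weak topology. Concavity gives $f_\lambda(h)\le e^{\bar uh^2/2}$ on $\mathcal B$. Hence $\mathcal B$ is compact, and convergence in $\mathcal B$ implies locally uniform convergence of $f_\lambda$ and of all its derivatives. Set
\[
\CC=\{\lambda:\ R^n\lambda\text{ is defined and belongs to }\mathcal B\text{ for all }n\ge0\}.
\]

\begin{lemma}\label{key}
{\rm(a)} The set $\CC$ is compact and $R:\CC\to\CC$ is continuous. There is a continuous $\Psi:\CC\to\R$ such that $\Psi(R\lambda)>\Psi(\lambda)$ unless $R\lambda=\lambda$.

{\rm(b)} For $\delta\le1/2$, the only fixed point of $R$ in $\G$ is $\lambda_*=\gamma_1$. For $\delta>1/2$ there is exactly one fixed point $\lambda_*\in\G\setminus\{\gamma_1\}$. It lies in $\G_0$ and satisfies $M_2>1$, $M_4<3M_2^2$.

{\rm(c)} Let $\lambda\in\G_0$. For each $r>0$, either the variance of $R^n\lambda^{(r)}$ tends to $0$, or it tends to $\infty$, or $R^n\lambda^{(r)}\to\lambda_*$ in $\mathcal B$. The last case occurs for some $r$.
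\end{lemma}

This lemma is proved in Section \ref{last}.

\begin{corollary}\label{conv}
If the parameters are critical, then $\lambda_n\to\lambda_*$ in $\mathcal B$.
\end{corollary}

\begin{proof}
We have $\lambda_n\in\mathcal B$. Suppose that $\lambda_{n_j}\to\lambda$ and $\lambda_{n_j+1}\to\lambda'$. Under the normalized measure $e^{-\theta\|\omega\|^2/2}\mu_{n+1}(d\omega)$, the variable $s$ is distributed as $\ell\sum_is_i$, with independent $s_i$ of law $\lambda_n$. The weight is bounded, and $\|\omega\|^2-s^2\to0$ in probability by (\ref{perp}). Passing to the limit gives $\lambda'=R\lambda$. By compactness, $\lambda_{n_j}\to\lambda$ thus implies $\lambda_{n_j+1}\to R\lambda$. By iteration, $\lambda\in\CC$.

Extend $\Psi$ continuously to $\mathcal B$. Suppose that $\Psi(\lambda_n)$ does not converge. Choose $c$ strictly between its lower and upper limits and different from $\Psi(\gamma_1)$ and $\Psi(\lambda_*)$. Then $\Psi(\lambda_n)\ge c>\Psi(\lambda_{n+1})$ for infinitely many $n$. A limit point along these $n$ satisfies $\Psi(\lambda)\ge c\ge\Psi(R\lambda)$. It is therefore a fixed point with $\Psi(\lambda)=c$, which is impossible.

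So $\Psi(\lambda_n)$ converges, and every limit point of $\lambda_n$ is fixed by $R$. It follows that the distance between $\lambda_n$ and $\lambda_{n+1}$ tends to zero. As there are at most two limit points, $\lambda_n$ converges. Lemmas \ref{key}(b) and \ref{notgauss} identify the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\beta$. Consider the set of $J$ for which some $u_n<1$, and the set for which some $u_n>\bar u$. They are open and disjoint. Both are nonempty, since $u_0$ is proportional to $J$. Hence some value $J_c=J_c(\beta)$ is critical. Corollary \ref{conv} and Lemma \ref{zero} give (a).

By Proposition \ref{known}(i), $u_n/J$ is nondecreasing in $J$. So $\limsup u_n<M_2$ for $J<J_c$, and $\liminf u_n>M_2$ for $J>J_c$. By Corollary \ref{conv}, no such $J$ is critical. Thus $u_n=O(K^{-n})$ for $J<J_c$, and $u_n\ge c\vk^{n(1-\delta)}$ for $J>J_c$. Since $\Gamma^{\alpha,n}_{2k}=\vk^{nk(\delta-\alpha)}\Gamma^{\delta,n}_{2k}$, claims (b) and (c) follow from (\ref{perp}), Proposition \ref{known}(ii) and H\"older's inequality.

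For each $J$, the sets $\{\beta:J_c(\beta)>J\}=\bigcup_n\{\beta:u_n<1\}$ and $\{\beta:J_c(\beta)<J\}=\bigcup_n\{\beta:u_n>\bar u\}$ are open. Hence $J_c$ is continuous. The description of $\lambda_*$ is Lemma \ref{key}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{temp}]
For $a<0$, \cite[Lemma 5.2]{AKKK} gives
\[
\lim_{\beta\to0}u_0=0,\qquad \liminf_{\beta\to\infty}u_0\ge\zeta\mathfrak m(a/b)^2/36 .
\]
The first relation extends to all $a$ by Proposition \ref{known}(i). So $J_c(\beta)>J$ for small $\beta$, and we take $\beta_*=\min\{\beta:J_c(\beta)\le J\}$ whenever this set is nonempty. Under the stated condition it is nonempty, because $u_0>\bar u$ for large $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
Take $r_c$ from Lemma \ref{key}(c). By the Griffiths inequality, $r^{-2}u(R^n\lambda^{(r)})$ is nondecreasing in $r$. This leaves only the first alternative of that lemma for $r<r_c$, and only the second for $r>r_c$.
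\end{proof}

\section{Proof of Lemma \ref{key}}\label{last}

All measures on $\R$ in this section are symmetric, have positive variance and have a finite Laplace transform. We drop the subscript $\lambda$ when it is clear, and set
\[
\chi=m',\qquad v=-m'',\qquad F(h)=f(h)e^{-h^2/2}.
\]
Let $Z$ be a standard Gaussian variable, $\sigma^2=\theta/\vk$, and $TG(h)=\E\,G(\rho h+\sigma Z)$. This is Mehler's operator. It is self-adjoint, positive definite and Hilbert--Schmidt in $L^2(\bar\gamma)$, where $\bar\gamma=\gamma_{\sigma^2/(1-\rho^2)}$. By (\ref{R}),
\begin{equation}\label{fR}
f_{R\lambda}(h)=\mathrm{const}\cdot\E\,f\big(\ell(h+\sqrt\theta Z)\big)^\vk .
\end{equation}
Completing the square in (\ref{fR}), and differentiating (\ref{fR}), we get respectively
\begin{equation}\label{N}
F_{R\lambda}=N(F):=\frac{T(F^\vk)}{T(F^\vk)(0)},\qquad m_{R\lambda}=\rho^{-1}Pm .
\end{equation}
Here $P$ is the Markov operator with kernel
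\begin{equation}\label{P}
P(h,dy)=\mathrm{const}(h)\cdot F(y)^\vk e^{-(y-\rho h)^2/2\sigma^2}dy .
\end{equation}
If $R\lambda=\lambda$, then $P$ is symmetric with respect to $\pi=\mathrm{const}\cdot F^{\vk+1}\bar\gamma$.

Write $\lambda\preceq\tilde\lambda$ if $m\le\tilde m$ on $[0,\infty)$, that is, if $\tilde F/F$ is nondecreasing there. The family $\lambda^{(r)}$ increases with $r$ in this order.

\begin{lemma}\label{order}
Let $\lambda\preceq\tilde\lambda$, and let $R\tilde\lambda$ be defined, with finite Laplace transform. Then the same is true of $R\lambda$, and $Pm\le\tilde Pm\le\tilde P\tilde m$ on $(0,\infty)$. In particular, $R\lambda\preceq R\tilde\lambda$. The first inequality is strict unless $\lambda=\tilde\lambda$.
\end{lemma}

\begin{proof}
The first claim follows from $f\le\tilde f$ and (\ref{fR}). Under both kernels, the conditional expectation of an odd function $\phi(y)$ given $|y|$ is $\phi(|y|)\tanh(\rho h|y|/\sigma^2)$. This gives the second inequality. For $\phi=m$ and $h>0$, this expression is strictly increasing in $|y|$. The density of $\tilde P(h,\cdot)$ with respect to $P(h,\cdot)$ is proportional to $(\tilde F/F)^\vk$, which is nondecreasing in $|y|$. Chebyshev's covariance inequality completes the proof.
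\end{proof}

\begin{lemma}\label{compact}
Claim {\rm(a)} of Lemma \ref{key} holds. Two fixed points in $\G$ that are comparable under $\preceq$ coincide. Every fixed point $\lambda\in\G\setminus\{\gamma_1\}$ lies in $\G_0$ and has $u(\lambda)>1$.
\end{lemma}

\begin{proof}
The relation $\lambda'=R\lambda$ says that the normalized measure $e^{-\theta s^2/2}\lambda'(ds)$ is the law of $\ell\sum_i s_i$. It is therefore preserved under weak limits. Since $\mathcal B$ is compact, $\CC$ is compact and $R$ is continuous on it.

For $\lambda\in\G$, the ratio $m(h)/h$ decreases to a limit $u_\infty$. Suppose that all $R^n\lambda$ are defined and lie in $\G$. Then $u_\infty\le1$. Indeed, otherwise $\gamma_{u_\infty}\preceq\lambda$ and Lemma \ref{order} would make all $R^n\gamma_{u_\infty}$ defined, contrary to (\ref{gauss}). So for $\epsilon>0$ the increasing open sets $\{\lambda:m(j)<(1+\epsilon)j\}$, $j\in\mathbb{N}$, cover $\CC$, and one of them contains $\CC$. Thus
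\begin{equation}\label{Fb}
F(h)\le C_\epsilon e^{\epsilon h^2}
\end{equation}
uniformly on $\CC$. The bound (\ref{Fb}) also holds for each fixed point in $\G$.

With norms and scalar products taken with respect to $\bar\gamma$, define
\[
\Psi(\lambda)=\frac{(F^\vk,TF^\vk)}{\|F\|_{\vk+1}^{2\vk}} .
\]
It is positive, and continuous on $\CC$ by (\ref{Fb}). Put $G=F/\|F\|_{\vk+1}$, $c=\|TG^\vk\|_{\vk+1}$ and $G_1=TG^\vk/c$. H\"older's inequality gives $\Psi(\lambda)\le c$, with equality only if $G_1=G$. The Schwarz inequality for the positive operator $T$ gives
\[
c^2=(G_1^\vk,TG^\vk)^2\le\Psi(R\lambda)\Psi(\lambda).
\]
This proves (a).

Let $\lambda\preceq\tilde\lambda$ be fixed points in $\G$. By (\ref{N}), $Pm=\rho m$ and $\tilde P\tilde m=\rho\tilde m$. The measure $\tilde\pi$ has all moments by (\ref{Fb}), and the symmetry of $\tilde P$ yields
\[
\int\tilde m\,(\tilde Pm-Pm)\,d\tilde\pi=0 .
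\]
The integrand is even, so $\lambda=\tilde\lambda$ by Lemma \ref{order}.

Finally, let $\lambda\ne\gamma_1$ be a fixed point in $\G$. It is not comparable with $\gamma_1$, so $u_\infty<1<u(\lambda)$. Then $f\le Ce^{uh^2/2}$ for some $u<1$. Iterating (\ref{fR}) and using (\ref{gauss}), we obtain such a bound with arbitrarily small $u>0$. Hence $\lambda\in\G_0$.
\end{proof}

We shall use the maximum principle in the following standard form.

\begin{lemma}\label{MP}
Let $U\subset\R^d$ be open. Let $w$ be smooth and polynomially bounded on $\bar U\times[0,\theta]$, and nonnegative for $t=0$ and on $\partial U$. Suppose that
$\partial_tw\ge\frac12\Delta w+B\cdot\nabla w+cw$
wherever $w<0$, with $|B|\le C(1+|x|)$ and $c\le C(1+|x|^2)$. Then $w\ge0$.
\end{lemma}

\begin{proof}
For large $A$, the function $Y=\exp((1+At)(1+|x|^2))$ satisfies the strict inequality for $0\le t\le1/A$. So $w+\epsilon Y$, which is positive near infinity, cannot have a first zero. Let $\epsilon\to0$ and repeat on successive time intervals.
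\end{proof}

For $\lambda\in\G_0$ and $0\le t\le\theta$, we interpolate (\ref{fR}) by
\[
f_0(h)=f(\ell h)^\vk,\quad f_t(h)=\E f_0(h+\sqrt tZ),\quad
P_t\phi(h)=\frac{\E\,(f_0\phi)(h+\sqrt tZ)}{f_t(h)} .
\]
Put $m_t=f_t'/f_t$, $\chi_t=m_t'>0$, $v_t=-m_t''$ and $\D=\partial_t-\frac12\partial_h^2-m_t\partial_h$. Then $m_0(h)=\rho^{-1}m(\ell h)$ and $m_\theta=m_{R\lambda}$. The heat equation for $f_t$ gives
\begin{equation}\label{pde}
\D m_t=0,\qquad \D\chi_t=\chi_t^2,\qquad \D v_t=3\chi_tv_t,\qquad \D m_t^3=-3m_t\chi_t^2 .
\end{equation}
Let $\mathcal P$ be the class of smooth functions that are polynomially bounded together with each of their derivatives.

\begin{lemma}\label{flow}
Let $\lambda\in\G_0$. Uniformly in $t$, we have $m_t\in\mathcal P$, $m_t(h)=o(h)$ as $h\to\infty$, and $P_t\phi\in\mathcal P$ for $\phi\in\mathcal P$. For $t>0$, we have $v_t>0$ on $(0,\infty)$ and $v_t'(0)>0$. In particular, $R\G_0\subset\G_0$.
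\end{lemma}

\begin{proof}
Since $\lambda\in\G_0$, we have $\theta|m_0(y)|\le\epsilon|y|+C_\epsilon$ for each $\epsilon\in(0,1)$. Integration by parts gives
\[
P_t[y^{2k}]=P_t\big[(h+tm_0(y))y^{2k-1}\big]+(2k-1)tP_t[y^{2k-2}].
\]
By H\"older's inequality,
\begin{equation}\label{mom}
\big(P_t[y^{2k}](h)\big)^{1/2k}\le\frac{|h|}{1-\epsilon}+C_{k,\epsilon}.
\end{equation}
The ratio $f_0^{(j)}/f_0$ at $h$ is the $j$th moment of a measure with mean $m_0(h)$. Since $\chi_0\le\chi_0(0)$, the centered Laplace transform of this measure is at most $e^{\chi_0(0)x^2/2}$. Hence $|f_0^{(j)}/f_0|\le C_j(1+|h|)^j$. Now
$(f_tP_t\phi)^{(j)}/f_t=P_t[(f_0\phi)^{(j)}/f_0]$, and in particular $m_t=P_tm_0$. With (\ref{mom}), this proves the first three claims and the bound $\chi_t\le C(1+h^2)$.

Lemma \ref{MP} and (\ref{pde}) give $v_t\ge0$ on $(0,\infty)$, because $v_t(0)=0$. As $\lambda$ is not Gaussian, $v_0\not\equiv0$. The strong maximum principle and Hopf's boundary lemma give the strict inequalities.
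\end{proof}

Every $\lambda\in\G$ satisfies $\lambda\preceq\gamma_{u(\lambda)}$. So by Lemmas \ref{order} and \ref{flow}, the variances along an orbit in $\G_0$ obey (\ref{down}), as well as (\ref{up}). Thus, for $\lambda\in\G_0$,
\begin{equation}\label{tri}
\lambda\in\CC\quad\text{or}\quad u(R^n\lambda)\to0\quad\text{or}\quad u(R^n\lambda)\to\infty .
\end{equation}
In particular, all fixed points in $\G$ lie in $\CC$. By dominated convergence, $u(R^n\lambda^{(r)})$ is continuous in $r$. The last two cases of (\ref{tri}) therefore occur for disjoint nonempty open sets of $r$, and
\begin{equation}\label{ray}
\text{for every }\lambda\in\G_0\text{ there is }r>0\text{ with }\lambda^{(r)}\in\CC .
\end{equation}

The next two lemmas locate the threshold $\delta=1/2$.

\begin{lemma}\label{trivial}
If $\delta\le1/2$, then $R$ has no fixed point in $\G_0$.
\end{lemma}

\begin{proof}
Suppose that $\lambda$ is one, and set
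\[
z_t=\frac{m_t-h\chi_t}{m_t^3\chi_t}.
\]
This function is smooth and even in $h$. It is nonnegative, and positive for $t>0$. Since $m_\theta=m$,
\begin{equation}\label{kick}
z_0(h)=\vk^{2\delta-1}z_\theta(\ell h)\le z_\theta(\ell h).
\end{equation}
For $w=m_t/\chi_t-h=m_t^3z_t$, equations (\ref{pde}) give
\[
\D w=-\frac{v_t}{\chi_t}-\frac{m_tv_t^2}{\chi_t^3}=-\Big(\frac{v_t}{\chi_t}+\frac{\chi_t}{m_t}\Big)w',
\]
and hence
\begin{equation}\label{zeq}
\partial_tz_t=\frac12z_t''+Bz_t'-\frac{3v_t}{m_t}z_t,\qquad
B=m_t+\frac{2\chi_t}{m_t}-\frac{v_t}{\chi_t}.
\end{equation}
For $h>0$ we have $B\le m_t+2/h$, and this bound is $o(h)$ at infinity.

We check that $z_t$ is polynomially bounded. Take $k=1$ and $1-\epsilon>\ell^{1/2}$ in (\ref{mom}). By Markov's inequality, $P_t(h,\{|y|\le\ell^{-1/2}h\})$ is bounded below by a positive constant for large $h$. Since $\chi$ decreases on $[0,\infty)$, for such $h$
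\[
\chi_t(h)=P_t(\chi_0+m_0^2)-(P_tm_0)^2\ge P_t\chi_0(h)\ge c\,\chi(\ell^{1/2}h).
\]
Iterating this at $t=\theta$ bounds $\chi$ from below by a negative power of $h$. The same then holds for all $\chi_t$. As $z_t\le1/(m_t^2\chi_t)$, we get $z_t=o(h^p)$ uniformly, for some $p\ge2$.

Let $Y_t=e^{ct}h^p$, with $c>0$ so small that $e^{c\theta}\ell^p<1$. There is $h_0$ such that $\partial_tY>\frac12Y''+BY'$ for $h>h_0$. The function $z-\epsilon Y$ attains its maximum on $[0,\infty)\times[0,\theta]$. By (\ref{zeq}), this does not happen at a point with $h>h_0$ and $t>0$. By (\ref{kick}) and $Y_0(h)>Y_\theta(\ell h)$, it does not happen with $h>h_0$ and $t=0$ either. Letting $\epsilon\to0$, we see that $z$ itself attains its supremum. By (\ref{kick}), it does so at a point with $t>0$.

At that point $\partial_tz_t\ge0$, $z_t'=0$ and $z_t''\le0$. The last term in (\ref{zeq}) is strictly negative by Lemma \ref{flow}, which is a contradiction. This covers $h=0$, where $Bz_t'$ and $v_t/m_t$ take the limiting values $2z_t''(0)$ and $v_t'(0)/\chi_t(0)>0$.
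\end{proof}

\begin{lemma}\label{repel}
If $\delta>1/2$ and $\lambda\in\CC\cap\G_0$, then $R^n\lambda$ does not converge to $\gamma_1$.
\end{lemma}

\begin{proof}
Suppose that it does. Since $\ell^2K^3=\vk^{2\delta-1}>1$, we can fix $c\in(0,3)$ and $M>0$ such that $\eta=1-4\theta/M$ satisfies $\eta\ge\rho^2$ and $\ell^2K^c\eta>1$.

Consider the interpolation from $R^n\lambda$ to $R^{n+1}\lambda$. Here $f_t$ is proportional to the Laplace transform of $e^{-(\theta-t)s^2/2}R^{n+1}\lambda(ds)$. So $\chi_t\to1/(K-t)$ as $n\to\infty$, uniformly in $t$ and locally uniformly in $h$. For large $n$ it follows that $3\chi_t^2\le3\chi_t(0)^2\le4$ everywhere, and that $3\chi_t\ge c/(K-t)$ on the set $\{\rho^2m_t^2\le M\}$, which is uniformly bounded.

By Lemma \ref{flow}, for a fixed large $n$ there is $\epsilon>0$ such that $R^n\lambda$ satisfies
\begin{equation}\label{ind}
v\ge\epsilon\,m\,(1-m^2/M)\quad\text{on }[0,\infty).
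\end{equation}
Put
\[
\underline v_t=\epsilon\ell^2\Big(\frac K{K-t}\Big)^cm_t\Big(1-\frac{\rho^2(m_t^2+4t)}M\Big).
\]
Then $v_0\ge\underline v_0$ by (\ref{ind}). By (\ref{pde}), $\D(m_t^3+4tm_t)=(4-3\chi_t^2)m_t\ge0$ for $h\ge0$. So $\D\underline v_t\le3\chi_t\underline v_t$ wherever $\underline v_t>0$. Lemma \ref{MP} gives $v_t\ge\underline v_t$.

At $t=\theta$ this yields (\ref{ind}) for $R^{n+1}\lambda$, with $\epsilon$ multiplied by $\ell^2K^c\eta>1$. By induction, $v'(0)\to\infty$ along the orbit, which is impossible in $\mathcal B$.
\end{proof}

In the next three lemmas, $\lambda\in\G_0$ is a fixed point and $L=\vk P$. The operator $L$ is the linearization of $R$, acting on perturbations of $\log f$ modulo constants. By Lemma \ref{flow}, $v>0$ on $(0,\infty)$.

\begin{lemma}\label{ratio}
Let $\phi\in\mathcal P$ be even, with $\phi'>0$ and $\phi'/v$ nondecreasing on $(0,\infty)$. Then $L\phi$ has the same properties, and $(L\phi)'/v$ is strictly increasing.
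\end{lemma}

\begin{proof}
Put $\phi_t=P_t[\phi(\ell\,\cdot)]$ and $w_t=\phi_t'$. Then $\phi_\theta=P\phi$, $\D\phi_t=0$ and $\D w_t=\chi_tw_t$. As in Lemma \ref{flow}, $w_t>0$ on $(0,\infty)$. On the wedge $0<x<y$ consider
\[
W_t(x,y)=v_t(x)w_t(y)-v_t(y)w_t(x).
\]
It vanishes on the boundary and is nonnegative at $t=0$. By (\ref{pde}),
\begin{multline*}
\big(\partial_t-\tfrac12\Delta-m_t(x)\partial_x-m_t(y)\partial_y\big)W_t\\
=\big(\chi_t(x)+3\chi_t(y)\big)W_t+2\big(\chi_t(x)-\chi_t(y)\big)v_t(x)w_t(y).
\end{multline*}
The last term is strictly positive for $t>0$. Lemma \ref{MP} gives $W_t\ge0$. At an interior zero with $t>0$, the left side would be nonpositive and the right side positive. Hence $W_\theta>0$.
\end{proof}

Let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(\pi)$, where $\pi$ is normalized to be a probability measure.

\begin{lemma}\label{spectrum}
The even subspace of $L^2(\pi)$ has an orthonormal basis of eigenfunctions $\psi_0=1,\psi_1,\psi_2,\dots$ of $L$, with eigenvalues $\vk=\xi_0>\xi_1>\xi_2>\dots>0$. Moreover, $\langle hm,\psi_1\rangle>0$ and
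\[
\xi_2<1<\xi_1<\vk^\delta .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: oscillation.} Identify even functions with functions on $(0,\infty)$. The kernel of $L$ with respect to $\pi$ is a positive multiple of
\[
E(h)E(y)\cosh(\rho hy/\sigma^2),\qquad E(h)=e^{-\rho^2h^2/2\sigma^2}/F(h).
\]
The operator is unitarily equivalent to a multiple of $F^{(\vk-1)/2}\,T\,F^{(\vk-1)/2}$ on even functions, and $F$ is bounded. So $L$ is compact and positive definite. The form of the kernel also shows that $L\phi$ is smooth, and that $\phi\mapsto(L\phi)'(h)$ is a bounded functional on $L^2(\pi)$ for each $h$.

The kernel is strictly totally positive: expand $\cosh$ in its power series and apply the Cauchy--Binet formula. Hence each exterior power of $L$ has a strictly positive kernel on $\{0<h_0<\dots<h_j\}$. By the Perron--Frobenius theorem, its top eigenvalue $\xi_0\cdots\xi_j$ is simple and its eigenfunction $\det[\psi_i(h_k)]_{i,k\le j}$ has no zeros. So the $\xi_j$ are simple. Taking $j=1,2$ and choosing signs, we find that $\psi_1$ is strictly increasing on $(0,\infty)$ and that $\psi_2$ is a strictly convex function of $\psi_1$.

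Call a continuous nonconstant even function $w\in L^2(\pi)$ a \emph{valley} if on $(0,\infty)$ it is first nonincreasing and then nondecreasing; either part may be absent. We claim that
\begin{equation}\label{valley}
w\text{ a valley and }\langle w,\psi_1\rangle=0\quad\Longrightarrow\quad\langle w,\psi_2\rangle>0 .
\end{equation}
We may assume that $\langle w,1\rangle=0$. Then $\{h>0:w(h)<0\}$ is a nonempty proper subinterval $(x_1,x_2)$ of $(0,\infty)$. If $x_1=0$, then $\langle w,\psi_1-\psi_1(x_2)\rangle>0$, which is false. The case $x_2=\infty$ is excluded in the same way. So we can choose $c_0,c_1$ such that $\psi_2-c_1\psi_1-c_0$ vanishes at $x_1$ and $x_2$. By convexity, this function is negative between these points and positive outside. Its scalar product with $w$ is positive, which proves (\ref{valley}).

\emph{Step 2: three identities.} Let $\operatorname{Cov}$ be the covariance under $P(h,dy)$. Differentiation in $h$ and integration by parts in (\ref{P}) give
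\[
(P\phi)'=\frac{\rho}{\sigma^2}\operatorname{Cov}(y,\phi),\qquad
P\big[(Ky-\theta m(y)-\rho h)\phi\big]=\sigma^2P[\phi'] .
\]
Recall that $Pm=\rho m$. The second formula with $\phi=1$ gives $P[y]=\rho(h+\theta m)/K$. The first with $\phi=m$ and $\phi=y$, and the second with $\phi=m$, then give
\[
\operatorname{Cov}(y,m)=\sigma^2\chi,\quad
\operatorname{Cov}(y,y)=\frac{\sigma^2(1+\theta\chi)}K,\quad
\operatorname{Cov}(m,m)=\frac{K\chi-P\chi}{\vk}.
\]
Since $\vk\rho^2=K$ and $\vk\sigma^2=\theta$, we obtain
\begin{align*}
L(m^2)&=Km^2+K\chi-\vk^{-1}L\chi,\\
L(hm)&=hm+\theta(m^2+\chi),\\
K\,L(h^2)&=h^2+2\theta hm+\theta^2(m^2+\chi)+\theta .
\end{align*}
For $j\ge1$, let $A_j$, $B_j$, $D_j$, $I_j$ be the scalar products of $\psi_j$ with $m^2$, $hm$, $h^2$, $\chi$ respectively. The first two identities give
\[
(K-\xi_j)(A_j+I_j)=-(1-\vk^{-1})\xi_jI_j,\qquad (\xi_j-1)B_j=\theta(A_j+I_j).
\]
Eliminating $A_j+I_j$ and using the third identity, we get
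\begin{align}
(K-\xi_j)(\xi_j-1)B_j&=-\theta(1-\vk^{-1})\xi_jI_j,\label{id1}\\
(K\xi_j-1)D_j&=\theta(\xi_j+1)B_j.\label{id2}
\end{align}
On $(0,\infty)$, the functions $hm$ and $\psi_1$ strictly increase and $\chi$ strictly decreases. So $B_1>0>I_1$, and (\ref{id1}) gives $1<\xi_1<K$.

\emph{Step 3: $I_2>0$.} Since $(-\chi)'=v$, Lemma \ref{ratio} shows that $(L^n(-\chi))'/v$ is strictly increasing for each $n\ge1$. By Step 1, $\xi_1^{-n}(L^n(-\chi))'\to|I_1|\psi_1'$ pointwise. Hence $\psi_1'/v$ is nondecreasing. The function $w=\chi-I_1\psi_1$ is orthogonal to $\psi_1$, and
\[
w'=v\,\big(|I_1|\psi_1'/v-1\big).
\]
It is not constant, since otherwise $(L(-\chi))'/v$ would equal $\xi_1$ identically. So $w$ is a valley, and $I_2=\langle w,\psi_2\rangle>0$ by (\ref{valley}).

\emph{Step 4: $\xi_2<1$.} Suppose that $\xi_2\ge1$. Put $p_j=\theta(\xi_j+1)/(K\xi_j-1)$ for $j=1,2$. Then $p_2>p_1>0$, and $D_j=p_jB_j$ by (\ref{id2}). The function $w=h^2-p_1hm$ is orthogonal to $\psi_1$. It is a valley, because $w'/h=2-p_1(m/h+\chi)$ is strictly increasing. By (\ref{valley}), $(p_2-p_1)B_2>0$. Thus the left side of (\ref{id1}) with $j=2$ is nonnegative. The right side is negative by Step 3, a contradiction.
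\end{proof}

By Lemma \ref{key}(a), $\Psi$ converges along each orbit in $\CC$, so all limit points of such an orbit are fixed points.

\begin{lemma}\label{basin}
The fixed point $\lambda$ has a neighbourhood in $\CC$ whose points all converge to $\lambda$ under iteration of $R$.
\end{lemma}

\begin{proof}
Let $X$ be the Banach space of even continuous functions vanishing at infinity, with the supremum norm. Then $F\in X$, and the map $N$ of (\ref{N}) is smooth near its fixed point $F$. For $G=F\phi\in X$ we have $\|\phi\|_{L^2(\pi)}\le C\|G\|_X$ and
\[
N'(F)G=F\cdot\big(L\phi-L\phi(0)\big).
\]
This operator is compact. Indeed, the functions $T(F^{\vk-1}G)$ with $\|G\|_X\le1$ are equicontinuous and dominated by $T(F^{\vk-1})\in X$.

The bounded functional $\varpi(G)=\langle G/F,\psi_1\rangle$ is nonzero and satisfies $\varpi\circ N'(F)=\xi_1\varpi$. Let $F\phi$ be an eigenvector in the complexified kernel of $\varpi$, with eigenvalue $\xi\ne0$. Then $\phi(0)=0$, so $\phi$ is not constant. Hence $\langle\phi,\psi_j\rangle\ne0$ for some $j\ge2$, and $\xi=\xi_j$. By Lemma \ref{spectrum}, $F$ is a hyperbolic fixed point with stable subspace $\ker\varpi$.

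We apply the stable manifold theorem for smooth, not necessarily invertible, maps of Banach spaces \cite[Section 6]{Ru}. It gives a $C^1$ function $\Xi$ near $F$, with $\Xi(F)=0$ and $\Xi'(F)=\varpi$, such that $\Xi(G)=0$ implies $N^n(G)\to F$.

The curve $r\mapsto F^{(r)}=f(rh)e^{-h^2/2}$ is $C^1$ in $X$, since $m(h)=o(h)$. Its tangent at $r=1$ is $Fhm$, and $\varpi(Fhm)>0$ by Lemma \ref{spectrum}. So we can choose $r_-<1<r_+<2$ close to $1$ with
\[
\Xi(F^{(r_-)})<0<\Xi(F^{(r_+)}).
\]
Fix $h_0>0$ with $m(h_0)<h_0/8$. The same inequality holds for $\tilde\lambda\in\CC$ near $\lambda$, and concavity then gives $\tilde F^{(r)}\le Ce^{-h^2/4}$ for $0<r\le2$. Therefore $\tilde F^{(r)}\to F^{(r)}$ in $X$ as $\tilde\lambda\to\lambda$, uniformly in $r\in[r_-,r_+]$.

For $\tilde\lambda$ close to $\lambda$ there is thus an $r$ with $\Xi(\tilde F^{(r)})=0$, so that $F_{R^n\tilde\lambda^{(r)}}\to F$. By Lemma \ref{order}, $R^n\tilde\lambda$ and $R^n\tilde\lambda^{(r)}$ are ordered in the same way for all $n$. Hence each limit point of $R^n\tilde\lambda$ is a fixed point comparable with $\lambda$. It equals $\lambda$ by Lemma \ref{compact}.
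\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Claim (a) was proved in Lemma \ref{compact}. For $\delta\le1/2$, claim (b) follows from Lemmas \ref{compact} and \ref{trivial}. Every orbit in $\CC$ then converges to $\gamma_1$, and (c) follows from (\ref{tri}) and (\ref{ray}).

Let $\delta>1/2$. The set $\CC\cap\G_0$ is nonempty, by (\ref{ray}) applied to the Ising measure. By Lemma \ref{repel}, the orbit of any $\lambda\in\CC\cap\G_0$ has a limit point other than $\gamma_1$. This is a fixed point in $\G_0$, and by Lemma \ref{basin} the whole orbit converges to it. Denote it by $R^\infty\lambda$. By Lemma \ref{basin} and the continuity of $R$, the map $R^\infty$ is locally constant on $\CC\cap\G_0$.

Let $\lambda^0,\lambda^1\in\G_0$ be fixed points, and let $s_0,s_1$ be independent with these laws. For $p\in[0,1]$ and $r>0$, the law $\nu_{p,r}$ of
\[
r\big(\sqrt{1-p}\,s_0+\sqrt p\,s_1\big)
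\]
belongs to $\G_0$. The set $S=\{(p,r):\nu_{p,r}\in\CC\}$ is compact, because $\CC$ is closed and the bounds on the variance keep $r$ away from $0$ and $\infty$. By (\ref{ray}), $S$ projects onto $[0,1]$.

On $S$, the map $(p,r)\mapsto R^\infty\nu_{p,r}$ is locally constant, so it has finitely many level sets, all compact. For fixed $p$ its values are comparable by Lemma \ref{order}, hence equal by Lemma \ref{compact}. The projections of the level sets thus partition $[0,1]$ into finitely many closed sets, and there can be only one. Since $(0,1),(1,1)\in S$, we conclude that $\lambda^0=\lambda^1$.

So there is exactly one fixed point $\lambda_*\in\G\setminus\{\gamma_1\}$. It has $M_2>1$ by Lemma \ref{compact}, and $3M_2^2-M_4=v'(0)>0$ by Lemma \ref{flow}. This proves (b). Claim (c) again follows from (\ref{tri}) and (\ref{ray}).
\end{proof}

\end{document}
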